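\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,fullpage,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Zpbar}{\overline{\mathbb{Z}}_p}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
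\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\ps}[1]{[[ #1 ]]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{Heegner points and quadratic twists of analytic rank one in $p$-power towers of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} \footnotesize
\noindent Fix a prime $p$ and a positive integer $M$ prime to $p$. We show that there is one finite set of quadratic characters such that, for all $n$, every weight two newform on $\Gamma_0(Mp^n)$ has a twist of analytic rank exactly one by a character in this set. For these levels, this proves the analogue for central derivatives of a conjecture of Hoffstein and Kontorovich, with a constant in place of their $N^\epsilon$. We also show that a fixed finite set of imaginary quadratic fields gives enough Heegner points to generate all the others over the Hecke algebra, up to index prime to $p$. As an application, all the Jacobians $J_0(Mp^n)$ have Zariski dense sets of points over a single multiquadratic field.
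\end{abstract}

\section{Introduction}

In all that follows, $p$ is a prime number (possibly $2$) and $M$ is a positive integer prime to $p$. A newform will always mean a normalized cuspidal newform of weight two and trivial character. If $f$ is a newform, we write $N_f$ for its level and $A_f$ for the corresponding quotient of $J_0(N_f)$. For a fundamental discriminant $d$ (we allow $d=1$), let $\chi_d$ be the associated quadratic character, let $w(f,d)$ be the root number of $f\otimes\chi_d$, and put
\[ r(f,d)=\ord_{s=1}L(f\otimes\chi_d,s). \]
Bump, Friedberg and Hoffstein \cite{BFH} and Murty and Murty \cite{MM} proved the existence of discriminants $d$ with $r(f,d)=1$, and Friedberg and Hoffstein \cite{FH} showed that $d$ may be subjected to any finite set of local conditions compatible with the root number. By the theorem of Gross and Zagier \cite{GZ}, each such $d$ produces a point of infinite order on $A_f$ over $\QQ(\sqrt d)$.

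It is natural to ask how large $|d|$ has to be. For the central value, this question was raised by Hoffstein and Kontorovich \cite{HK}. They found a twist with $r(f,d)=0$ and $|d|\ll_\epsilon N_f^{1+\epsilon}$ when $w(f,1)=1$, and they conjectured that $|d|\ll_\epsilon N_f^{\epsilon}$ is enough. Dunn \cite{Du} lowered the exponent for certain cube-free levels under a subconvexity hypothesis. For the central derivative, Petrow \cite{Pe} evaluated a first moment with explicit dependence on the level under the generalized Riemann hypothesis. The resulting bound for $|d|$ is again of size $N_f$, up to logarithms. Bounds independent of the weight have recently been obtained for central values of forms of level one (see \cite{Zag}), but they do not concern derivatives. A related problem is to bound the discriminants needed to generate the group of Heegner points. The Heegner points on $A_f$ are coefficients of a Jacobi form of index $N_f$ by \cite{GKZ}, so that a bound of Sturm type necessarily grows with $N_f$. Non-vanishing theorems for Heegner points in which the quadratic field varies, such as those of Burungale and Tian \cite{BT}, treat one newform at a time.

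We study both problems in the depth aspect, that is, for the set
\[ \cF(M,p)=\{\text{newforms } f \text{ such that } N_f \text{ divides } Mp^n \text{ for some } n\ge0\}. \]
It turns out that the discriminants need not grow at all. Our two main theorems are the following.

\begin{theorem}[{Theorem~\ref{thm:twist}}]\label{thm:A}
There is a constant $C(M,p)$ such that every $f\in\cF(M,p)$ satisfies $r(f,d)=1$ for some fundamental discriminant $d$ with $|d|\le C(M,p)$.

Moreover, let $d_0$ be a fundamental discriminant and let $S$ be a finite set of primes. Then there is a finite set $\cD$ of fundamental discriminants with the following properties.
\begin{enumerate}[$(a)$]
\item If $d\in\cD$, then $d/d_0$ is a square in $\RR$ and in $\QQ_\ell$ for every $\ell\in S$.
\item If $f\in\cF(M,p)$ and $w(f,d_0)=-1$, then $r(f,d)=1$ for some $d\in\cD$.
\end{enumerate}
\end{theorem}

Let $\cK$ be the set of imaginary quadratic fields of odd discriminant in which all primes dividing $Mp$ split. For $K\in\cK$ and $f\in\cF(M,p)$, let $y_{K,f}\in A_f(\QQ)$ be the trace to $\QQ$ of a Heegner point with complex multiplication by $\cO_K$. We denote by $\cH_f$ the Hecke submodule of $A_f(\QQ)/A_f(\QQ)_{\mathrm{tors}}$ generated by all the points $y_{K,f}$.

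\begin{theorem}[{Theorem~\ref{thm:Heegner}}]\label{thm:B}
There is a finite subset $\cK_0\subset\cK$ such that, for every $f\in\cF(M,p)$, the points $y_{K,f}$ with $K\in\cK_0$ generate a Hecke submodule of $\cH_f$ whose index is finite and prime to $p$.
\end{theorem}

These results have two limitations. The finite sets come from an ascending chain condition and so are not effective. Also, we have no control of their dependence on $M$ and $p$, and the conjecture of Hoffstein and Kontorovich for arbitrary levels remains open, as does its analogue for derivatives.

The proofs rest on the fact that the $p$-adic logarithm of a Heegner point, regarded as a function of $f$, belongs to a single Noetherian ring which does not depend on the quadratic field. This is closely related to the work of Bertolini, Darmon and Prasanna \cite{BDP}, who expressed such logarithms as values of $p$-adic modular forms, and to its extension by Liu, Zhang and Zhang \cite{LZZ} to arbitrary ramification at $p$. Kriz and Li \cite{KrL} used this expression to transfer the non-vanishing of a Heegner point between congruent elliptic curves. Interpolation along a Hida family is due to Howard \cite{Ho} and Castella \cite{Ca}. For finiteness results on eigenforms of fixed tame level obtained from Galois deformation theory, see also Calegari and Talebizadeh Sardari \cite{CS}. The integrality statement that we require is proved here directly, from a trace relation on the ordinary locus. No hypothesis is made on residual representations or on the local component of $f$ at $p$.

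The article is organized in the following way. In \S\ref{S:alg}, we introduce the Hecke algebra of the tower, recall why it is Noetherian, and give a criterion for a function on newforms to belong to it. In \S\ref{S:local}, we bound the logarithms of ordinary points on $J_0(Mp^n)$ independently of $n$ (see Proposition~\ref{prop:bounded}). In \S\ref{S:Heegner}, we apply this bound to Heegner points attached to genus characters and obtain a general finiteness statement (Proposition~\ref{prop:finite}). Theorems~\ref{thm:A} and \ref{thm:B} are deduced in \S\ref{S:proofs}, where we also give the application to Zariski density (see Corollary~\ref{cor:dense}).

\section{Algebraic preliminaries}\label{S:alg}

We view $\Qbar$ as a subfield of $\CC$ and fix an embedding $\Qbar\hookrightarrow\Qpbar$. The valuation $v$ of $\Qpbar$ is normalized by $v(p)=1$. The $m$-th coefficient of a power series $g$ in $q$ is written $a_m(g)$.

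\subsection{The Hecke algebra of the tower}

For $n\ge2$, let $\cN_n$ be the finite set of newforms whose level is equal to $Mp^m$ for some $m$ with $2\le m\le n$, and put $\cN=\bigcup_n\cN_n$. Each $\cN_n$ is stable under $\Gal(\Qbar/\QQ)$. By the theory of Atkin and Lehner, every $f\in\cN$ satisfies
\begin{equation}\label{eq:AL}
a_{pm}(f)=0\quad\text{for all } m\ge1,\qquad\qquad a_\ell(f)\in\{0,1,-1\}\quad\text{for all primes }\ell\mid M.
\end{equation}

\begin{defn}
For $m\ge1$, let $T_m$ be the function $f\mapsto a_m(f)$. We write $\TT_n$ for the $\Zp$-span of the $T_m$ in the ring of functions $\cN_n\to\Zpbar$, and we set $\TT=\varprojlim_n\TT_n$.
\end{defn}

By the Hecke relations, $\TT_n$ is the $\Zp$-algebra generated by the $T_\ell$ for $\ell$ prime. It is finitely generated as a $\Zp$-module. Thus $\TT$ is a profinite ring, which we regard as a ring of functions on $\cN$. The next result is well known, and we include the argument for completeness.

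\begin{proposition}\label{prop:noeth}
The ring $\TT$ is Noetherian.
\end{proposition}

\begin{proof}
Let $\TT'$ be the closed $\Zp$-subalgebra generated by the $T_\ell$ with $\ell\nmid Mp$. By \eqref{eq:AL}, we have $T_p=0$, and $T_\ell^3=T_\ell$ for $\ell\mid M$. The subring $\TT'[T_\ell:\ell\mid M]$ is therefore a finite $\TT'$-module. It is compact and dense, so it is equal to $\TT$. It remains to show that $\TT'$ is Noetherian.

Let $G$ be the Galois group of the maximal extension of $\QQ$ unramified outside $Mp\infty$, and let $\rho_f:G\to\mathrm{GL}_2(\Qpbar)$ be the representation attached to $f\in\cN$. Only finitely many semisimplified residual representations $\bar\rho_f$ occur. Indeed, a reducible one is a sum of two characters of conductor dividing $Mp$. An irreducible one has prime-to-$p$ conductor dividing $M$, and so it arises from an eigenform of level dividing $M$ and weight at most $p^2$, by the strong form of Serre's conjecture \cite{KW}. Hence $\TT'$ is a finite product of profinite local rings with finite residue fields.

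For $\sigma\in G$, let $t(\sigma)$ be the function $f\mapsto\tr\rho_f(\sigma)$. Since $t(\mathrm{Frob}_\ell)=T_\ell$, Chebotarev's theorem shows that $t$ is a continuous map from $G$ to $\TT'$. Together with the cyclotomic character, it defines a two-dimensional determinant in the sense of Chenevier \cite[Lemma 1.9]{Ch}. Each local factor of $\TT'$ thus receives a continuous homomorphism from the universal deformation ring of its residual determinant. This homomorphism is surjective, because its image is closed and contains the $T_\ell$. As $G$ satisfies Mazur's finiteness condition, the universal deformation ring is Noetherian by \cite[Propositions 3.3 and 3.7]{Ch}. The proposition follows.
\end{proof}

\subsection{Functions on the set of newforms}

Let $V_n\subset\Qpbar\ps{q}$ be the $\Qpbar$-span of $\cN_n$, and put $S_n=V_n\cap\Zp\ps q$. Since $\cN_n$ is Galois stable, $V_n$ has a basis contained in $\ZZ\ps q$. Hence $S_n$ is a free $\Zp$-module of finite rank which spans $V_n$.

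\begin{lemma}\label{lem:dual}
Let $\phi:\bigcup_nV_n\to\Qpbar$ be a linear map such that $\phi(S_n)\subset\Zp$ for all $n\ge 2$. Then the restriction of $\phi$ to $\cN$ belongs to $\TT$.
\end{lemma}

\begin{proof}
By the definition of $S_n$, the map $S_n/pS_n\to\Fp\ps q$ is injective. The functionals $a_m$ therefore span the dual of $S_n/pS_n$, and by Nakayama's lemma they generate $\Hom_{\Zp}(S_n,\Zp)$. So $\phi$ agrees on $S_n$, and hence on $V_n$, with a finite sum $\sum c_ma_m$, where $c_m\in\Zp$. Its restriction to $\cN_n$ is then $\sum c_mT_m\in\TT_n$. These restrictions are compatible as $n$ varies.
\end{proof}

\section{Modular Jacobians over local fields}\label{S:local}

For $n\ge0$, we write $X_n=X_0(Mp^n)$ and $J_n=J_0(Mp^n)$. We map $X_n$ to $J_n$ by $x\mapsto[x]-[\infty]$. A weight two cusp form $g$ on $\Gamma_0(Mp^n)$ with coefficients in $\Qpbar$ gives a differential $\omega_g=g\,dq/q$ on $X_n$, which is the pullback of a unique invariant differential on $J_n$. Pairing the latter with the $p$-adic logarithm of $J_n$, we obtain a homomorphism
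\[ \log_g:J_n(\Qpbar)\longrightarrow\Qpbar \]
which depends linearly on $g$. If $g$ has coefficients in $\Qp$, then $\log_g$ maps $J_n(\Qp)$ into $\Qp$.

\subsection{The ordinary locus}

In order to work with fine moduli spaces, we fix a multiple $M'\ge5$ of $M$ which is prime to $p$. Let $\cY_0$ be the smooth affine curve over $\Zp$ classifying pairs $(E,Q)$, where $E$ is an elliptic curve and $Q$ is a point of exact order $M'$. Let $\cY_n$ classify triples $(E,Q,C)$, where in addition $C\subset E$ is a subgroup scheme which is \'etale locally isomorphic to $\mu_{p^n}$. This is an open subscheme of the moduli scheme of level $\Gamma_1(M')\cap\Gamma_0(p^n)$ of Katz and Mazur. The forgetful map $\cY_n\to\cY_0$ is \'etale, and for $n\ge1$ it identifies the special fibre of $\cY_n$ with the ordinary locus in the special fibre of $\cY_0$ (see \cite[Chapter 13]{KM}). In particular, $\cY_n$ is smooth over $\Zp$ and its special fibre is geometrically irreducible. The generic fibre of $\cY_n$ maps to $X_n$ by
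\[ (E,Q,C)\longmapsto\big(E,\langle (M'/M)Q\rangle+C\big), \]
and we keep the notation $\omega_g$ for the pullback of $\omega_g$.

We shall use the $q$-expansion principle in the following form.

\begin{lemma}\label{lem:qexp}
Let $n\ge1$, and let $g$ be a weight two cusp form on $\Gamma_0(Mp^n)$ with coefficients in $\Zp$. Then $\omega_g$ extends to a section of $\Omega^1_{\cY_n/\Zp}$.
\end{lemma}

\begin{proof}
We may assume that $g\ne0$. Let $a$ be the least integer such that $p^a\omega_g$ extends to $\cY_n$. Then $p^a\omega_g$ has nonzero restriction to the special fibre. Let $k$ be a finite field of characteristic $p$ which contains the $M'$-th roots of unity, and let $W=W(k)$. The Tate curve $(\mathbb G_m/q^\ZZ,\zeta_{M'},\mu_{p^n})$ is a $W((q))$-point of $\cY_n$, at which $p^a\omega_g$ pulls back to $p^ag\,dq/q$. The reduction of this point has $j$-invariant $q^{-1}+\cdots$. So it lies over the generic point of the special fibre and, since $dj/dq\neq0$, the induced map from differentials on the special fibre to $k((q))\,dq$ is injective. Hence $p^ag\not\equiv0\pmod p$. As $g$ is integral, we conclude that $a\le0$.
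\end{proof}

\begin{defn}
An \emph{ordinary point} is a point $x=(E,Q)\in\cY_0(\Zpbar)$ such that $E$ has ordinary reduction. It lifts to the point $(E,Q,E[p^n]^0)$ of $\cY_n(\Zpbar)$, where $E[p^n]^0$ is the connected component of $E[p^n]$. We write $x_n\in X_n(\Qpbar)$ for the image of this lift. For a cusp form $g$ on $\Gamma_0(Mp^n)$, we set
\[ \lambda_g(x)=\log_g([x_n]-[\infty]). \]
\end{defn}

The standard degeneracy map $X_{n+1}\to X_n$ sends $x_{n+1}$ to $x_n$ and $\infty$ to $\infty$, and it preserves $q$-expansions of differentials. Thus $\lambda_g(x)$ does not change if $g$ is regarded as a form of level $Mp^{n+1}$.

\subsection{Logarithms of ordinary points}

We first establish a trace relation in which the points that occur do not depend on $n$.

\begin{lemma}\label{lem:trace}
Let $x$ be an ordinary point. There exist ordinary points $y_1,\dots,y_p$ with the following properties.
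\begin{enumerate}[$(a)$]
\item For every regular function $u$ on $\cY_0$ and every $j$, we have $v\big(u(y_j)-u(x)\big)\ge1/p$.
\item For every $n\ge2$ and every $g\in V_n$, we have $\sum_{j=1}^p\lambda_g(y_j)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=(E,Q)$. Let $E'=E/E[p]^0$, let $Q'$ be the image of $Q$ in $E'$, and put $x'=(E',Q')$. The generic fibre of $E'$ has $p$ subgroups of order $p$ other than $E'[p]^0$. Let $D_1,\dots,D_p$ be their closures in $E'$. These are not connected, so they are \'etale. We define
\[ y_j=(E_j,Q_j),\qquad\text{where } E_j=E'/D_j \text{ and } Q_j \text{ is the image of } p^{-1}Q'. \]
Here $p^{-1}$ is the inverse of $p$ modulo $M'$.

We have $E_j[p]^0=E'[p]/D_j$. Multiplication by $p$ on $E'$ therefore identifies $E_j/E_j[p]^0$ with $E'$, and it carries the image of $Q_j$ to $Q'$. Over $\Zpbar/p$, the quotient of an ordinary elliptic curve by its connected subgroup of order $p$ is its Frobenius twist. So the Frobenius twists of $y_j$ and of $x$ modulo $p$ are both equal to $x'$ modulo $p$. In other words, $u(y_j)^p\equiv u(x')\equiv u(x)^p\pmod p$. This gives $(u(y_j)-u(x))^p\equiv0\pmod p$, which is (a).

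The \'etale isogeny $E'\to E_j$ maps $E'[p^n]^0$ isomorphically onto $E_j[p^n]^0$. By the modular description of the correspondence $U_p$ on $X_n$, it follows that
\[ U_p\big([x'_n]-[\infty]\big)=\sum_{j=1}^p\big([y_{j,n}]-[\infty]\big). \]
This correspondence sends $\omega_g$ to the differential attached to $\sum_m a_{pm}(g)q^m$, which is zero for $g\in V_n$ by \eqref{eq:AL}. Hence $\log_g\circ\, U_p=0$, and (b) follows.
\end{proof}

\begin{proposition}\label{prop:bounded}
For every ordinary point $x$, every $n\ge2$ and every $g\in S_n$, we have $p\,\lambda_g(x)\in\Zpbar$.
\end{proposition}

\begin{proof}
Let $y_1,\dots,y_p$ be as in Lemma~\ref{lem:trace}. By part (b) of that lemma,
\[ p\,\lambda_g(x)=\sum_{j=1}^p\big(\lambda_g(x)-\lambda_g(y_j)\big), \]
so it is enough to show that each summand is integral.

By part (a), the lifts of $x,y_1,\dots,y_p$ to $\cY_n$ all reduce to the same point $\bar x$. Choose a finite field $k$ over which $\bar x$ is defined, and put $W=W(k)$. Since $\cY_n\to\cY_0$ is \'etale, the completed local ring of $\cY_{n,W}$ at $\bar x$ is $W\ps t$, where $t$ may be taken to be a regular function on $\cY_{0,W}$. By Lemma~\ref{lem:qexp}, we have $\omega_g=B(t)\,dt$ with $B\in W\ps t$.

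As $\cY_{n,W}$ is smooth, the map from its generic fibre to $J_n$ extends to a morphism from $\cY_{n,W}$ to the N\'eron model of $J_n$ over $W$. After subtracting its value at $t=0$, this morphism sends the formal disc $\mathrm{Spf}\,W\ps t$ to the formal group of the N\'eron model. On the points of the formal group, $\log_g$ is given by the formal primitive of the invariant differential. Consequently, $\lambda_g$ is given on the whole residue disc of $\bar x$ by a convergent power series in $t$ whose derivative is $B(t)$.

Now expand $B(t(x)+s)=\sum_{i\ge1}b_is^{i-1}$, where $b_i\in\Zpbar$, and put $s_j=t(y_j)-t(x)$. Then
\[ \lambda_g(y_j)-\lambda_g(x)=\sum_{i\ge1}b_i\,\frac{s_j^{\,i}}{i}. \]
Since $t$ is a $W$-linear combination of regular functions on $\cY_0$, Lemma~\ref{lem:trace}(a) gives $v(s_j)\ge1/p$. Furthermore, $i\ge p^{v(i)}\ge p\,v(i)$ for every $i\geq 1$. Thus $v(s_j^{\,i}/i)\ge0$ for all $i$, and the sum is integral.
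\end{proof}

\section{Heegner points attached to genus characters}\label{S:Heegner}

\subsection{Heegner points at a fixed level}

\begin{defn}
A pair $\bd=(d_1,d_2)$ of coprime odd fundamental discriminants is said to be \emph{admissible} (for $Mp$) if $d_1>0>d_2$ and $\chi_{d_1}(\ell)=\chi_{d_2}(\ell)=1$ for every prime $\ell\mid Mp$. We say that $\bd$ is \emph{good} for a newform $f$ if
\[ r(f,d_1)+r(f,d_2)=1. \]
\end{defn}

Let $\bd$ be an admissible pair. The field $K=\QQ(\sqrt{d_1d_2})$ is imaginary quadratic of odd discriminant $d_1d_2$, and every prime dividing $Mp$ splits in it. Let $H$ be its Hilbert class field, and let $\chi:\Pic(\cO_K)\to\{\pm1\}$ be the genus character which corresponds to the unramified extension $K(\sqrt{d_1})/K$. It is trivial when $d_1=1$.

Let $\fp$ be the prime of $K$ above $p$ determined by our embedding. Choose an ideal $\fM$ such that $\cO_K/\fM\cong\ZZ/M\ZZ$. For $\fa\in\Pic(\cO_K)$, let $E_\fa$ be the elliptic curve over $\Qbar$ with $E_\fa(\CC)\cong\CC/\fa$. The Heegner points
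\[ x_{\fa,n}=\big(E_\fa,E_\fa[\fM\fp^n]\big)\in X_n(H) \]
are permuted by $\Gal(H/K)\cong\Pic(\cO_K)$ through translation of the class $\fa$ (see \cite{Gr}). Therefore
\[ P_{\bd,n}=\sum_{\fa\in\Pic(\cO_K)}\chi(\fa)\big([x_{\fa,n}]-[\infty]\big) \]
is a point of $J_n$ defined over $\QQ(\sqrt{d_1},\sqrt{d_2})$. As $\chi_{d_1}(p)=\chi_{d_2}(p)=1$, our embedding sends this field into $\Qp$. Thus
\begin{equation}\label{eq:rational}
P_{\bd,n}\in J_n(\Qp).
\end{equation}
If $f$ is a newform of level $Mp^n$, we write $P_{\bd,f}$ for the image of $P_{\bd,n}$ in $A_f$. The ring $R_f=\ZZ[a_m(f):m\ge1]$ acts on $A_f$, and the invariant differentials of $A_f$ are spanned by those attached to the Galois conjugates $f^\sigma$ of $f$.

\begin{proposition}\label{prop:GZ}
Let $f$ be a newform of level $Mp^n$ and let $\bd$ be an admissible pair. The following statements are equivalent.
\begin{enumerate}[$(a)$]
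\item The pair $\bd$ is good for $f$.
\item The point $P_{\bd,f}$ has infinite order.
\item We have $\log_{f^\sigma}(P_{\bd,n})\ne0$ for some conjugate $f^\sigma$ of $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $L(f/K,\chi,s)=L(f\otimes\chi_{d_1},s)\,L(f\otimes\chi_{d_2},s)$. For $d$ prime to $N_f$, the root number of the twist is
\begin{equation}\label{eq:sign}
w(f,d)=\chi_d(-N_f)\,w(f,1).
\end{equation}
The two factors therefore have opposite root numbers, and (a) is equivalent to $L'(f/K,\chi,1)\ne0$. By the formula of Gross and Zagier \cite[Theorem I.6.3]{GZ}, this derivative is a nonzero multiple of the N\'eron--Tate height of the $f$-isotypic component of $P_{\bd,n}$ in $J_n(H)\otimes\CC$. Now $A_f(H)\otimes\QQ$ is a vector space over the field $R_f\otimes\QQ$, and the component in question is the image of $P_{\bd,f}$ under extension of scalars from this field to $\CC$. So it is nonzero precisely when (b) holds.

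Finally, the kernel of the logarithm on $A_f(\Qp)$ is the torsion subgroup. This proves the equivalence of (b) and (c).
\end{proof}

\subsection{Heegner points along the tower}

We now let $n$ vary. The following proposition places the Heegner points of all admissible pairs in one ring.

\begin{proposition}\label{prop:interp}
For every admissible pair $\bd$, there is an element $\cL_\bd\in\TT$ such that
\[ \cL_\bd(f)=p\,\log_f(P_{\bd,n}) \]
for all $n\ge2$ and all newforms $f$ of level $Mp^n$.
\end{proposition}

\begin{proof}
Since $p$ splits in $K$, each $E_\fa$ has good ordinary reduction over $\Zpbar$. The action of $\cO_K$ on its Lie algebra is given by our embedding, so $E_\fa[\fp^n]$ is the connected part of $E_\fa[p^n]$. Choose a point $Q_\fa$ of order $M'$ such that $(M'/M)Q_\fa$ generates $E_\fa[\fM]$. Then $x_\fa=(E_\fa,Q_\fa)$ is an ordinary point, and its image in $X_n$ is $x_{\fa,n}$ for every $n$. For $g\in V_n$, we thus have
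\[ p\,\log_g(P_{\bd,n})=\sum_{\fa}\chi(\fa)\,p\,\lambda_g(x_\fa). \]
The right-hand side is independent of $n$, so it defines a linear form on $\bigcup_nV_n$. If $g\in S_n$, the left-hand side lies in $\Qp$ by \eqref{eq:rational}, while the right-hand side lies in $\Zpbar$ by Proposition~\ref{prop:bounded}. We may therefore apply Lemma~\ref{lem:dual}.
\end{proof}

\begin{remark}\label{rk:divisors}
The set $\cF(M,p)$ is the union of the finitely many newforms of level dividing $Mp$ and of the sets $\cN$ attached to the divisors of $M$. A pair which is admissible for $Mp$ remains admissible when $M$ is replaced by a divisor. So the constructions above apply to each of these divisors, and $P_{\bd,f}$ is defined for every $f\in\cF(M,p)$.
\end{remark}

\begin{proposition}\label{prop:finite}
Let $\cP$ be any set of admissible pairs. There is a finite subset $\cP_0\subset\cP$ with the following property. If $f\in\cF(M,p)$ and some pair in $\cP$ is good for $f$, then some pair in $\cP_0$ is good for $f$.
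\end{proposition}

\begin{proof}
Finitely many newforms can be accommodated by adding one pair for each of them. By Remark~\ref{rk:divisors}, it is thus enough to treat $f\in\cN$. By Proposition~\ref{prop:noeth}, the ideal of $\TT$ generated by the $\cL_\bd$ with $\bd\in\cP$ is already generated by those with $\bd$ in a finite subset $\cP_0$.

Suppose that $\bd\in\cP$ is good for $f\in\cN$. By Proposition~\ref{prop:GZ}, we have $\cL_\bd(f^\sigma)\ne0$ for some conjugate $f^\sigma\in\cN$. Evaluation at $f^\sigma$ is a ring homomorphism, so $\cL_{\bd'}(f^\sigma)\ne0$ for some $\bd'\in\cP_0$. A second application of Proposition~\ref{prop:GZ} shows that $\bd'$ is good for $f$.
\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

We use two further results from the literature. The first is a case of \cite[Theorem B]{FH}.

\begin{itemize}
\item[(FH)] Let $f$ be a newform, let $\Sigma$ be a finite set of primes containing those dividing $2N_f$, and let $\varepsilon\in\{\pm1\}$. There are infinitely many fundamental discriminants $d$ of sign $\varepsilon$ such that $\chi_d(\ell)=1$ for all $\ell\in\Sigma$ and $r(f,d)\le1$.
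\end{itemize}
The second is the theorem of Gross--Zagier and Kolyvagin--Logachev \cite{GZ,KL}.
\begin{itemize}
\item[(KL)] If $f$ is a newform with $r(f,1)=1$, then $A_f(\QQ)$ has rank $\dim A_f$, and the Tate--Shafarevich group of $A_f$ over $\QQ$ is finite.
\end{itemize}

We begin with Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:twist}
Let $S$ be a finite set of primes.
\begin{enumerate}[$(a)$]
\item There is a finite set $\cD$ of fundamental discriminants, all different from $1$ and satisfying $\chi_d(\ell)=1$ for $\ell\in S$, such that every $f\in\cF(M,p)$ has $r(f,d)=1$ for some $d\in\cD$.
\item Let $d_0$ be a fundamental discriminant. There is a finite set $\cD$ of fundamental discriminants $d$, with $d/d_0$ a square in $\RR$ and in $\QQ_\ell$ for $\ell\in S$, such that every $f\in\cF(M,p)$ with $w(f,d_0)=-1$ has $r(f,d)=1$ for some $d\in\cD$.
\end{enumerate}
\end{theorem}

\begin{proof}
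In case (a), we put $d_0=1$. Let $M_1$ be the prime-to-$p$ part of $Md_0^2$, and let $\Sigma$ consist of $S$ and the primes dividing $2Mpd_0$. Let $\cP$ be the set of pairs $(d_1,d_2)$ of coprime fundamental discriminants such that $d_1>1$, $d_2<0$ and $\chi_{d_1}(\ell)=\chi_{d_2}(\ell)=1$ for all $\ell\in\Sigma$. These pairs are admissible for $M_1p$.

We claim that every $h\in\cF(M_1,p)$ has a good pair in $\cP$. By (FH), there is $d_1>1$ with $\chi_{d_1}(\ell)=1$ for $\ell\in\Sigma$ and $r(h,d_1)\le1$. Applying (FH) again, with $\Sigma$ enlarged by the primes dividing $d_1$, we find $d_2<0$ such that $(d_1,d_2)\in\cP$ and $r(h,d_2)\le1$. By \eqref{eq:sign}, the integers $r(h,d_1)$ and $r(h,d_2)$ have opposite parity. Their sum is thus $1$, as claimed.

Proposition~\ref{prop:finite}, applied to $M_1$, now gives a finite subset $\cP_0\subset\cP$ which contains a good pair for every $h\in\cF(M_1,p)$. For (a), we let $\cD$ be the set of all entries of the pairs in $\cP_0$.

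For (b), we take $\cD=\{d_0d_1:(d_1,d_2)\in\cP_0\}$. Each $d_1$ is positive, prime to $d_0$, and a square in $\QQ_\ell$ for $\ell\in S$. So $\cD$ consists of fundamental discriminants with the required local behaviour. Let $f\in\cF(M,p)$ satisfy $w(f,d_0)=-1$, and let $h$ be the newform attached to $f\otimes\chi_{d_0}$. Its level divides $N_fd_0^2$, so $h\in\cF(M_1,p)$. Let $(d_1,d_2)\in\cP_0$ be good for $h$. By \eqref{eq:sign}, we have $w(h,d_1)=w(h,1)=-1$. Hence $r(f,d_0d_1)=r(h,d_1)=1$.
\end{proof}

To prove Theorem~\ref{thm:B}, we have to convert a relation between logarithms into a relation between global points. For this we use the $p$-adic analytic subgroup theorem \cite{FP,Ma}, in the following form. Let $A$ be an abelian variety over $\Qbar$, let $V$ be a $\Qbar$-subspace of $\Lie A$, and let $y\in A(\Qbar)$ be a point whose $p$-adic logarithm is a nonzero element of $V\otimes\CC_p$. Then $y$ lies in an algebraic subgroup of $A$ whose Lie algebra is contained in $V$.

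\begin{lemma}\label{lem:log}
Let $f$ be a newform and let $y\in A_f(\QQ)$ be a point of infinite order. Then $\ZZ y$ is Zariski dense in $A_f$, and $\log_{f^\sigma}(y)\ne0$ for every conjugate $f^\sigma$ of $f$.
\end{lemma}

\begin{proof}
The Zariski closure of $\ZZ y$ is an algebraic subgroup of positive dimension defined over $\QQ$. Since $A_f$ is simple over $\QQ$ (see \cite{Ri}), this closure is all of $A_f$. Suppose that $\log_{f^\sigma}(y)=0$. Then the logarithm of $y$ is a nonzero element of the kernel of $\omega_{f^\sigma}$, which is a hyperplane in $\Lie A_f$ defined over $\Qbar$. By the analytic subgroup theorem, $y$ lies in a proper algebraic subgroup. This contradicts the first assertion.
\end{proof}

If $K\in\cK$ has discriminant $D$, then $(1,D)$ is an admissible pair. We write $P_{K,f}$ and $\cL_K$ for the corresponding objects, so that $y_{K,f}=P_{K,f}+\overline{P_{K,f}}$. Complex conjugation acts on Heegner points as the Fricke involution, up to an element of $\Gal(H/K)$ (see \cite{Gr}), and differences of cusps are torsion. Hence, modulo torsion, we have
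\begin{equation}\label{eq:conj}
y_{K,f}=\big(1-w(f,1)\big)P_{K,f}.
\end{equation}

\begin{theorem}\label{thm:Heegner}
There is a finite subset $\cK_0\subset\cK$ such that, for every $f\in\cF(M,p)$, the points $y_{K,f}$ with $K\in\cK_0$ generate $\cH_f\otimes\Zp$ as a module over $R_f\otimes\Zp$. Equivalently, they generate an $R_f$-submodule of $\cH_f$ whose index is finite and prime to $p$.
\end{theorem}

\begin{proof}
Each $\cH_f$ is a finitely generated group, by the Mordell--Weil theorem. This gives the equivalence of the two formulations, and it allows us to disregard finitely many $f$. By Remark~\ref{rk:divisors}, it is enough to treat $f\in\cN$. By Proposition~\ref{prop:noeth}, there are $K_1,\dots,K_e\in\cK$ such that every $K\in\cK$ satisfies a relation
\begin{equation}\label{eq:relation}
\cL_K=\sum_{i=1}^e t_i\,\cL_{K_i},\qquad t_i\in\TT.
\end{equation}
We show that $\cK_0=\{K_1,\dots,K_e\}$ has the required property.

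Let $f\in\cN$. We may assume that $\cH_f\ne0$. By \eqref{eq:conj}, we then have $w(f,1)=-1$, and some $P_{K,f}$ has infinite order. Proposition~\ref{prop:GZ} gives $r(f,1)=1$. By (KL), the space $\cH_f\otimes\QQ$ has dimension one over $R_f\otimes\QQ$. Consider the map
\[ \Lambda:\cH_f\otimes\Zp\longrightarrow\prod_{f^\sigma}\Qpbar,\qquad y\longmapsto\big(p\,\log_{f^\sigma}(y)\big)_{f^\sigma}, \]
where the product is over the conjugates of $f$. The ring $R_f\otimes\Zp$ embeds in this product, and $\Lambda$ is linear over it. Any nonzero $y\in\cH_f$ is a basis of $\cH_f\otimes\Qp$ over $R_f\otimes\Qp$, and all coordinates of $\Lambda(y)$ are nonzero by Lemma~\ref{lem:log}. As $\cH_f$ is torsion-free, it follows that $\Lambda$ is injective.

By \eqref{eq:conj} and Proposition~\ref{prop:interp}, the element $\Lambda(y_{K,f})$ is the restriction of $2\cL_K$ to the set of conjugates of $f$. The restriction of $t_i$ to this set is an element $t_{i,f}$ of $R_f\otimes\Zp$, by the definition of $\TT$. So \eqref{eq:relation} and the injectivity of $\Lambda$ give
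\[ y_{K,f}=\sum_{i=1}^e t_{i,f}\,y_{K_i,f}\qquad\text{in }\cH_f\otimes\Zp. \]
Since this holds for every $K\in\cK$, the theorem follows.
\end{proof}

We close with two consequences of Theorem~\ref{thm:twist} for rational points. We write $A^{(d)}$ for the twist of an abelian variety $A$ over $\QQ$ by $\chi_d$.

\begin{corollary}\label{cor:rank}
For every $n\ge0$ and every $\QQ$-simple isogeny factor $A$ of $J_0(Mp^n)$, there is a fundamental discriminant $d$ with $|d|\le C(M,p)$ such that $A^{(d)}(\QQ)$ has rank exactly $\dim A$ and the Tate--Shafarevich group of $A^{(d)}$ is finite.
\end{corollary}

\begin{proof}
The variety $A$ is isogenous to $A_f$ for some $f\in\cF(M,p)$, and $A_f^{(d)}$ is isogenous to the variety attached to the newform $f\otimes\chi_d$. We apply Theorem~\ref{thm:twist}(a) and (KL).
\end{proof}

\begin{corollary}\label{cor:dense}
Let $r\ge1$ and let $S$ be a finite set of primes. There is a multiquadratic number field $F$, in which every prime of $S$ splits completely, such that the following hold for all $n\ge0$.
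\begin{enumerate}[$(a)$]
\item The group $J_0(Mp^n)(F)$ is Zariski dense in $J_0(Mp^n)$.
\item Every quotient $A$ of $J_0(Mp^n)$ over $\QQ$ satisfies $\rank A(F)\ge r\dim A$.
\end{enumerate}
\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:twist}(a) $r$ times. At each step, we enlarge $S$ by the primes dividing the discriminants already chosen. This produces pairwise disjoint finite sets $\cD_1,\dots,\cD_r$. Let $F$ be the field generated by the square roots of all their elements. The primes of $S$ split completely in $F$.

Let $f\in\cF(M,p)$. As in Corollary~\ref{cor:rank}, there are $d_i\in\cD_i$ such that $A_f^{(d_i)}(\QQ)$ has rank $\dim A_f$. These groups give rise to distinct eigenspaces of $\Gal(F/\QQ)$ in $A_f(F)\otimes\QQ$, so $\rank A_f(F)\ge r\dim A_f$. By the first assertion of Lemma~\ref{lem:log}, applied to $f\otimes\chi_{d_1}$, the group $A_f^{(d_1)}(\QQ)$ is Zariski dense in $A_f^{(d_1)}$. Hence $A_f(F)$ is Zariski dense in $A_f$. Both statements now follow, because every quotient of $J_0(Mp^n)$ over $\QQ$ is isogenous to a product of varieties $A_f$ with $f\in\cF(M,p)$.
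\end{proof}

\footnotesize
\begin{thebibliography}{99}

\bibitem{BDP} M. Bertolini, H. Darmon and K. Prasanna, Generalized Heegner cycles and $p$-adic Rankin $L$-series, Duke Math. J. 162 (2013), 1033--1148.

\bibitem{BFH} D. Bump, S. Friedberg and J. Hoffstein, Nonvanishing theorems for $L$-functions of modular forms and their derivatives, Invent. Math. 102 (1990), 543--618.

\bibitem{BT} A. Burungale and Y. Tian, Horizontal non-vanishing of Heegner points and toric periods, arXiv:1712.01465.

\bibitem{CS} F. Calegari and N. Talebizadeh Sardari, Vanishing Fourier coefficients of Hecke eigenforms, Math. Ann. 381 (2021), 1197--1215.

\bibitem{Ca} F. Castella, On the $p$-adic variation of Heegner points, J. Inst. Math. Jussieu 19 (2020), 2127--2164.

\bibitem{Ch} G. Chenevier, The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings, in: Automorphic forms and Galois representations, Vol. 1, London Math. Soc. Lecture Note Ser. 414, Cambridge Univ. Press, 2014, 221--285.

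\bibitem{Du} A. Dunn, On a problem of Hoffstein and Kontorovich, arXiv:2007.07765.

\bibitem{FH} S. Friedberg and J. Hoffstein, Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$, Ann. of Math. (2) 142 (1995), 385--423.

\bibitem{FP} C. Fuchs and D. H. Pham, The $p$-adic analytic subgroup theorem revisited, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015), 143--156.

\bibitem{Gr} B. Gross, Heegner points on $X_0(N)$, in: Modular forms (Durham, 1983), Ellis Horwood, 1984, 87--105.

\bibitem{GKZ} B. Gross, W. Kohnen and D. Zagier, Heegner points and derivatives of $L$-series. II, Math. Ann. 278 (1987), 497--562.

\bibitem{GZ} B. Gross and D. Zagier, Heegner points and derivatives of $L$-series, Invent. Math. 84 (1986), 225--320.

\bibitem{HK} J. Hoffstein and A. Kontorovich, The first non-vanishing quadratic twist of an automorphic $L$-series, arXiv:1008.0839.

\bibitem{Ho} B. Howard, Variation of Heegner points in Hida families, Invent. Math. 167 (2007), 91--128.

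\bibitem{KM} N. Katz and B. Mazur, Arithmetic moduli of elliptic curves, Ann. of Math. Stud. 108, Princeton Univ. Press, 1985.

\bibitem{KW} C. Khare and J.-P. Wintenberger, Serre's modularity conjecture (I), (II), Invent. Math. 178 (2009), 485--504 and 505--586; together with M. Kisin, Modularity of $2$-adic Barsotti--Tate representations, ibid., 587--634.

\bibitem{KL} V. Kolyvagin and D. Logachev, Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties, Leningrad Math. J. 1 (1990), 1229--1253; and its sequel over totally real fields, Math. USSR-Izv. 39 (1992), 829--853.

\bibitem{KrL} D. Kriz and C. Li, Congruences between Heegner points and quadratic twists of elliptic curves, arXiv:1606.03172.

\bibitem{LZZ} Y. Liu, S. Zhang and W. Zhang, A $p$-adic Waldspurger formula, Duke Math. J. 167 (2018), 743--833.

\bibitem{Ma} T. Matev, The $p$-adic analytic subgroup theorem and applications, arXiv:1010.3156.

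\bibitem{MM} M. R. Murty and V. K. Murty, Mean values of derivatives of modular $L$-series, Ann. of Math. (2) 133 (1991), 447--475.

\bibitem{Pe} I. Petrow, Moments of $L'(1/2)$ in the family of quadratic twists, Int. Math. Res. Not. IMRN (2014), 1576--1612.

\bibitem{Ri} K. Ribet, Twists of modular forms and endomorphisms of abelian varieties, Math. Ann. 253 (1980), 43--62.

\bibitem{Zag} Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists, preprint, arXiv:2612.28377.

\end{thebibliography}

\end{document}
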